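\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\CR}{CR}

\begin{document}
\title{Separating sums of multiplicative chaos measures\\ in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
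\maketitle

\section*{Abstract}
We ask whether a finite sum of multiplicative chaos measures determines its summands and the fields behind them. In every dimension $d\ge3$ we prove that it does, up to one global relabelling, for all sub-critical and critical parameters. In particular, both the hyperbolic cosine and the Wick square of a log-correlated Gaussian field determine the field up to one global sign. These statements are false for $d\le2$. The proof joins typical points of a summand by paths along which that summand dominates the others. We find such paths on a random conformal surface, which is bent towards high values of the field.

\tableofcontents

\section{Introduction and main results}

A log-correlated Gaussian field on a domain $D\subset\R^d$ is a centred Gaussian random distribution $X$ with covariance
\begin{equation}\label{eq:cov}
\log|x-y|^{-1}+g(x,y).
\end{equation}
We always assume that $g\in H^{s}_{loc}(D\times D)$ for some $s>d$. The planar Gaussian free field (GFF) and the four-dimensional membrane model are examples. Non-linear functions of such a field are defined by renormalization. The best known are the Wick square $:\!X^2\!:$ and Kahane's multiplicative chaos $e^{\gamma X}dx$, see \cite{Ka,RV}.

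A single chaos measure remembers its field. Berestycki, Sheffield and Sun \cite{BSS} proved this in the plane, and Vihko \cite{Vi} proved it in all dimensions, including the critical case. Aru and Junnila \cite{AJ} recovered $\nabla X$ from the imaginary chaos $e^{i\beta X}$ for $d\ge2$, and asked what is retained when only the sum $e^{i\beta X}+e^{-i\beta X}$ is observed. We solve the corresponding problem for real exponents in $d\ge3$, for arbitrary finite sums. The simplest examples are
\[
(e^{\gamma X}+e^{-\gamma X})\,dx\qquad\text{and}\qquad(e^{\gamma X^1}+\dots+e^{\gamma X^N})\,dx,
\]
with independent fields $X^i$. The summands are mutually singular, but they all look the same near their typical points. The problem is therefore global: one must decide whether two distant points belong to the same summand.

For the planar GFF this is impossible. The field can be reflected inside any loop of its $\mathrm{CLE}_4$ without changing its law, in analogy with the excursions of Brownian motion. This structure and its relation to the Wick square are studied in \cite{QW,ALS}. To our knowledge, it was not known whether a similar loss of information occurs for log-correlated fields in any dimension $d\ge3$. We show that it does not. Imaginary exponents are not treated here.

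\subsection{Main results}

Throughout, $D\subset\R^d$ is open and connected. We write $S$ for the $\R^N$-valued $\star$-scale invariant field of Section~\ref{sec:star}.

\begin{definition}
An $\R^N$-valued random distribution $X$ on $D$ is \emph{admissible} if every point of $D$ lies in a ball on which, possibly after enlarging the probability space, $X=S+H$ with $H$ a random continuous function.
\end{definition}

The function $H$ may be non-Gaussian and may depend on $S$. By \cite[Theorem A]{JSW}, two centred Gaussian fields whose covariances differ by an element of $H^s_{loc}$, $s>d$, can be coupled on any relatively compact subdomain so that their difference is H\"older continuous. Hence a vector of independent fields of the form \eqref{eq:cov} is admissible.

A \emph{set of exponents} is a non-empty finite set $A\subset\{a\in\R^N:0<|a|\le\sqrt{2d}\}$. Fix a smooth radial probability density $\rho$ supported in the unit ball, and put $\rho_\eps=\eps^{-d}\rho(\cdot/\eps)$ and $X_\eps=X*\rho_\eps$. For admissible $X$ we define
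\[
\nu^X_a(dx)=\lim_{\eps\to0}\eps^{|a|^2/2}e^{a\cdot X_\eps(x)}dx,
\]
with an additional factor $\sqrt{\log(1/\eps)}$ if $|a|=\sqrt{2d}$. The limit exists in probability in the vague topology.

\begin{maintheorem}\label{thm:A}
Let $d\ge3$. Let $X$ and $X'$ be admissible fields on $D$ with values in $\R^N$ and $\R^{N'}$, coupled in any way, and let $A\subset\R^N$ and $A'\subset\R^{N'}$ be sets of exponents. Almost surely the following holds. Whenever
\[
\sum_{a\in A}f_a\,\nu_a^X=\sum_{b\in A'}f'_b\,\nu_b^{X'}
\]
with continuous functions $f_a,f'_b\colon D\to(0,\infty)$, there is a bijection $\pi\colon A\to A'$ which preserves inner products and satisfies
\[
f_a\nu_a^X=f'_{\pi(a)}\nu^{X'}_{\pi(a)},\qquad a\cdot X+\log f_a=\pi(a)\cdot X'+\log f'_{\pi(a)}\qquad(a\in A).
\]
In particular, if $A$ spans $\R^N$, the orbit of $X$ under the finite group $O(A)=\{O\in O(N):OA=A\}$ is almost surely a measurable function of $\sum_{a\in A}\nu_a^X$.
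\end{maintheorem}

For a real Gaussian field, the Wick square is the random distribution $:\!X^2\!:\;=\lim_{\eps\to0}(X_\eps^2-\E X_\eps^2)$.

\begin{maintheorem}\label{thm:B}
Let $d\ge3$ and let $X$ be a log-correlated Gaussian field on $D$. The conditional law of $X$ given $:\!X^2\!:$ is almost surely $\frac12(\delta_X+\delta_{-X})$.
\end{maintheorem}

The restriction on the dimension is sharp.

\begin{maintheorem}\label{thm:C}
Let $X$ be a vector of $N$ independent zero-boundary GFFs on the unit disc ($d=2$), or its trace on $(-1,1)$ ($d=1$). Let $A$ be a set of exponents of norms less than $\sqrt{2d}$ which is invariant under the reflection in some linear hyperplane. Then the conditional law of $X$ given $\sum_{a\in A}\nu_a^X$ almost surely has no atoms. For $N=1$, the same is true of the conditional law given $:\!X^2\!:$.
\end{maintheorem}

Theorem~\ref{thm:C} is a short consequence of the Miller--Sheffield coupling \cite{ASW}, and for the planar Wick square it already follows from \cite{QW}. The new results are Theorems~\ref{thm:A} and~\ref{thm:B}.

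We outline the argument. The logarithms of the masses of small balls reveal $\max_a a\cdot S_n(x)$ at scale $e^{-n}$, uniformly in $x$. They also reveal whether this maximum is nearly tied. Hence the identity of the dominant summand can be followed along any path that avoids ties, and it remains to construct such paths between typical points.

That step is related to percolation of thick points. These are totally disconnected in the plane by Aru, Papon and Powell \cite{APP}, and contain paths in sufficiently high dimension by Ding, Gwynne and Zhuang \cite{DGZ}. We need less than thickness, since height $n^{0.89}$ suffices. However, we need it for $d=3$, with prescribed endpoints, and with all other components of the field much smaller. The principle that an extra dimension improves on a critical planar model goes back to Aizenman and Grimmett \cite{AG}, and was applied to smooth Gaussian fields in \cite{DRRV}. We implement it by bending a plane conformally, through a small angle $\delta$, at many scales. Each scale raises the field by an amount of order $\delta$, while conformality keeps the errors of order $\delta^2$, up to logarithms.

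\subsection*{Structure of the paper and notation}

Section~\ref{sec:prel} collects the tools. In Section~\ref{sec:proofs} we state a version of Theorem~\ref{thm:A} for $\star$-scale invariant fields, deduce Theorems~\ref{thm:A} and~\ref{thm:B} from it, and then prove it. That section ends with the proof of Theorem~\ref{thm:C}. Section~\ref{sec:app} contains applications.

Positive constants $c,C$ may change from line to line and never depend on $n$. ``With high probability'' means with probability tending to one as $n\to\infty$. For $d\ge2$ we identify the plane $P=\R^2\times\{0\}\subset\R^d$ with $\R^2$.

\section{Preliminaries}\label{sec:prel}

\subsection{$\star$-scale invariant fields}\label{sec:star}

Fix a smooth radial function $u\ge0$ supported in $B(0,1/2)$, with $u(0)>0$ and $\int u^2=1$, and put $k=u*u$. Equip $\mathbb H=\R^d\times(0,\infty)$ with the measure $\eps^{-d-1}dy\,d\eps$, and let $W$ be an $\R^N$-valued white noise on $\mathbb H$. Define
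\[
\kappa_x(y,\eps)=u\Big(\frac{x-y}\eps\Big),\qquad v_{x,t}=\kappa_x\1_{\{e^{-t}\le\eps\le1\}},\qquad S_t(x)=W(v_{x,t}).
\]
We take the version continuous in $(x,t)$, and $S=\lim_{t\to\infty}S_t$ in the sense of distributions. The components are independent, and
\begin{equation}\label{eq:K}
\E[S^1_s(x)S^1_t(y)]=K_{s\wedge t}(x,y),\qquad K_t(x,y)=\int_0^tk(e^r(x-y))\,dr\ge\Big(t\wedge\log\frac1{|x-y|}-C\Big)^+.
\end{equation}
Each component of $S$ has covariance \eqref{eq:cov} with smooth $g$. The process $(S_{s+t}-S_s)(e^{-s}x)$, indexed by $(x,t)$, has the law of $S_t(x)$. The restrictions of $(S_{s+t}-S_s)_{t\ge0}$ to sets at mutual distance at least $e^{-s}$ are independent.

\begin{lemma}\label{lem:osc}
Let $E$ be bounded. For large $n$, with probability at least $1-e^{-n}$,
\[
|S_s(x)-S_t(y)|\le C\sqrt{n\big(1+|t-s|+\log^+(e^{s\wedge t}|x-y|)\big)}\qquad(x,y\in E,\ 0\le s,t\le2n).
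\]
\end{lemma}

\begin{proof}
Cover $E\times[0,2n]$ by $e^{O(n)}$ cells $Q\times[j,j+1]$, with $Q$ a cube of side $e^{-j}$. Within a cell, increments have variance at most $C(|t-s|+e^j|x-y|)$. By Dudley's bound and the Borell--TIS inequality \cite{AT}, the oscillations on cells have uniformly sub-Gaussian tails. The increment between the centres of two cells has variance at most a constant times the bracket in the statement. Take a union bound over cells and pairs of cells.
\end{proof}

\subsection{Gaussian multiplicative chaos}

Write $\mu_a=\nu_a^S$ for $0<|a|\le\sqrt{2d}$. We use four known facts. For the first three see \cite{Ka,RV,Be} in the sub-critical case and \cite{DRSV1,DRSV2,JSW,La} in the critical case. The passage to vectors is immediate, because the part of $S$ orthogonal to $a$ is independent of $\mu_a$.

\begin{enumerate}
\item[(M1)] The measure $\mu_a$ exists and almost surely charges every non-empty open set. For continuous $H$ we have $\nu_a^{S+H}=e^{a\cdot H}\mu_a$.
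\item[(M2)] Almost surely, $S_t(x)/t\to a$ for $\mu_a$-almost every $x$.
\item[(M3)] Let $|a|<\sqrt{2d}$. Suppose that, for every fixed $x\ne y$, a measurable property of $(x,y,(S_t))$ holds almost surely when $S_t$ is replaced by $S_t+aK_t(x,\cdot)+aK_t(y,\cdot)$. Then almost surely it holds for $\mu_a\otimes\mu_a$-almost every $x\neq y$. This is Girsanov's formula.
\item[(M4)] There are deterministic functions $F_{\gamma,\eps}$ such that, for test functions $\psi$,
\[
\int\psi(x)\big(\log(\mu_a*\rho_\eps)(x)-F_{|a|,\eps}(x)\big)dx\longrightarrow\langle a\cdot S,\psi\rangle
\]
in probability as $\eps\to0$. This is \cite[Proposition 3.1]{Vi}.
\end{enumerate}

Splitting $S=S_n+(S-S_n)$ gives
\begin{equation}\label{eq:factor}
\mu_a(dx)=e^{a\cdot S_n(x)-|a|^2n/2}\mu_a^{(n)}(dx),
\end{equation}
where $e^{dn}\mu_a^{(n)}(e^{-n}\cdot)$ is the chaos of $(S-S_n)(e^{-n}\cdot)$. As in \cite{BSS,Vi}, the logarithm of a local mass is thus the coarse field plus a short-range noise. We need to remove this noise uniformly in space, and we do so with a median.

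Fix a set of exponents $A$ and $\theta>0$ with $4\theta<|a-b|$ for all distinct $a,b\in A$. For an integer $n$ put $m=\lceil n^{0.6}\rceil$. Given a sequence $\tau_n\to0$, call a ball $B$ of radius $e^{-n}$ \emph{good} if:
\begin{enumerate}
\item[(a)] $|\log\mu_a^{(n)}(B)+dn|\le\sqrt n$ for all $a\in A$;
\item[(b)] $\big|\min_{\overline B}v\cdot(S_{n+m}-S_n)+\sqrt{2d}\,|v|m\big|\le\tau_nm$ for all $v\in\frac12(A+A)$;
\item[(c)] for each $a\in A$, the set of $y\in B$ such that $|S_{n+s}(y)-S_n(y)-sa/2|\le\sqrt n+\theta s$ for all $s\ge0$ has positive $\mu^{(n)}_{a/2}$-measure.
\end{enumerate}
The maximum of $S^1_m/m$ over the unit ball tends to $\sqrt{2d}$ in probability. The upper bound follows from a union bound and Lemma~\ref{lem:osc}, and the lower bound from (M1) and (M2). By scaling, (M1) and (M2), we can therefore fix $\tau_n$ so that a given ball is good with high probability.

Let $[x]_n$ be a point of $e^{-n}\Z^d$ nearest to $x$. For $1\le i\le2n^2+1$, let $B_{n,i}(x)$ be the ball of radius $e^{-n}$ centred at $[x]_n+4ie^{-n}(1,0,\dots,0)$. For a measure $M$ put
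\[
L_n(M,x)=dn+\operatorname{median}_i\log M(B_{n,i}(x)).
\]

\begin{lemma}\label{lem:median}
Almost surely, for every bounded $E$, all large $n$ and all $x\in E$, more than half of the balls $B_{n,i}(x)$ are good. Moreover, almost surely, whenever $M=\sum_{a\in A_0}f_a\mu_a$ on an open set, with $\emptyset\ne A_0\subset A$ and $f_a$ continuous and positive,
\begin{equation}\label{eq:max}
L_n(M,x)=\max_{a\in A_0}\big(a\cdot S_n(x)-|a|^2n/2\big)+O\big(\sqrt{n\log n}\big)
\end{equation}
locally uniformly on that set.
\end{lemma}

\begin{proof}
For fixed $x$ the balls are good independently. So for large $n$ the majority is bad with probability at most $e^{-n^2}$. There are $O(e^{dn})$ values of $[x]_n$, and the Borel--Cantelli lemma gives the first claim. By \eqref{eq:factor}, (a) and Lemma~\ref{lem:osc}, the number $dn+\log M(B_{n,i}(x))$ equals the right side of \eqref{eq:max} for every good ball. Hence so does the median.
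\end{proof}

\subsection{Two couplings of Gaussian vectors}

\begin{lemma}\label{lem:cov}
Let $Y$ be a centred Gaussian vector with $\Sigma\le\Cov(Y)\le(1+\alpha)\Sigma$, where $\Sigma$ is positive definite. Then some linear image $\widetilde Y$ of $Y$ satisfies $\Cov(\widetilde Y)=\Sigma$ and $\Cov(Y-\widetilde Y)\le\alpha^2\Sigma$.
\end{lemma}

\begin{proof}
After a linear change of variables, $\Sigma=I$. Take $\widetilde Y=\Cov(Y)^{-1/2}Y$.
\end{proof}

The next lemma converts a gain at random places into a smaller gain at nearly all places.

\begin{lemma}\label{lem:spread}
Consider a finite graph with degrees at most $\Delta$. Attach to each vertex $p$ a fair bit $\omega_p$, a Bernoulli variable $\beta_p$ of fixed mean $\bar\beta>0$ and a standard Gaussian $\eta_p$, all independent. Put $B_p=\beta_p\omega_p\prod_{p'\sim p}(1-\omega_{p'})$. There is $c_0=c_0(\Delta,\bar\beta)>0$ with the following property. If $\Lambda\ge1$ and $0<\delta\le1/(100\Lambda)$, there are independent standard Gaussians $\eta'_p$, which are functions of $(\eta,B)$, such that
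\[
\eta_p+\delta B_p\ge\eta'_p+c_0\delta\1_{\{|\eta_p|\le\Lambda\}}\qquad\text{for all }p.
\]
\end{lemma}

\begin{proof}
Let $T_0(s)=s$ and $T_1(s)=s+\delta\min\{1,(\Lambda+3-|s|)^+\}$. Put $V_p=T_{B_p}(\eta_p)\le\eta_p+\delta B_p$. Let $F_i$ be the distribution function of $T_i(\eta_p)$. The change of variables formula gives $1/2\le F_1'/F_0'\le2$.

Fix $p$. Condition on all $V_{p'}$ with $p'\ne p$, and on all Bernoulli variables except $\beta_p$, $\omega_p$ and the $\omega_{p'}$ with $p'\sim p$. The excepted variables affect at most $(\Delta+1)^2$ factors of the likelihood, each by a factor at most $2$, and one of their values gives $B_p=1$. Hence $\P(B_p=1\mid V_{p'},\,p'\ne p)\ge2c_0$ for some $c_0(\Delta,\bar\beta)>0$.

Order the vertices. Let $F^p$ be the conditional distribution function of $V_p$ given the earlier $V_{p'}$. Since $F_1\le F_0$, we have $F^p\le(1-2c_0)F_0+2c_0F_1\le F_0$. The variables $F^p(V_p)$ are independent and uniform. So the $\eta'_p=F_0^{-1}(F^p(V_p))$ are independent standard Gaussians, and $\eta'_p\le V_p$. If $|\eta_p|\le\Lambda$, then $F_1(V_p)=F_0(V_p-\delta)$, and $F_0'$ varies by a factor less than $2$ on $[V_p-\delta,V_p]$. In that case $F^p(V_p)\le F_0(V_p-c_0\delta)$.
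\end{proof}

\subsection{Paths in a plane}

Let $d\ge2$. We show that two points of $P$ can be joined by a path on which all components of $S_n$ are much smaller than $n$.

\begin{lemma}\label{lem:circuit}
For large real $m$, with probability at least $1-\exp(-m^{0.1})$, there is a circuit in $[-0.9,0.9]^2\subset P$ which surrounds $(-0.6,0.6)^2$ and on which $S^1_m\le m^{0.6}$.
\end{lemma}

\begin{proof}
Consider the square lattice of mesh $1/(100\lceil e^m\rceil)$. Call an edge open if $S^1_m\le m^{0.55}$ on it. This percolation has the symmetries of the lattice. It is positively associated by Pitt's theorem \cite{Pi}, since $K_m\ge0$.

Take a lattice square of side at most $2$. If it has no open horizontal crossing, a dual vertical path crosses only closed edges. On the event of Lemma~\ref{lem:osc}, there is then a vertical lattice crossing on which $S_m^1>0$. By a rotation and a change of sign, this is no more likely than an open horizontal crossing. So the square is crossed with probability at least $1/3$.

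The theorem of K\"ohler-Schindler and Tassion \cite[Theorem 1]{KT} applies to every symmetric, positively associated bond percolation on $\Z^2$. It bounds the probability of crossing a rectangle the long way from below by a homeomorphism of the probability of crossing it the short way, and the homeomorphism depends only on the aspect ratio. Using four rectangles, we get an open circuit with probability at least $c$.

The minimum over lattice circuits of the maximum of $S^1_m$ is $1$-Lipschitz in the supremum norm, and $\Var S^1_m=m$. By Gaussian concentration it exceeds $m^{0.6}$ with probability at most $\exp(-cm^{0.2})$.
\end{proof}

\begin{lemma}\label{lem:flat}
Fix distinct $x,y\in P$ and a neighbourhood $O$ of the segment $[x,y]$. With high probability there is a path from $x$ to $y$ in $P\cap O$ on which $|S_n|\le n^{0.85}$.
\end{lemma}

\begin{proof}
In this proof let $I=\lceil n^{1/3}\rceil$ and $m=n/I$. For $1\le i<I$ put $Z_i=S_{(i+1)m}-S_{im}$. Call a site $z\in e^{-im}\Z^2$ \emph{open} if two conditions hold. First, $|Z_i|\le C_1m$ on $z+e^{-im}[-1,1]^2$. Second, for every unit vector $\mathbf e\in\R^N$ there is a circuit as in Lemma~\ref{lem:circuit}, scaled by $e^{-im}$ and centred at $z$, on which $\mathbf e\cdot Z_i\le2m^{0.6}$.

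Take $C_1$ large and apply Lemma~\ref{lem:circuit} to a $1/m$-net of unit vectors. This shows that a site is open with probability tending to one, uniformly in $i$. Sites at lattice distance at least $3$ in the supremum norm are independent. By a Peierls bound, with high probability and for all $i$, no $*$-connected set of $n$ closed sites comes within distance $1$ of $[x,y]$. We also assume the event of Lemma~\ref{lem:osc}, and that $|S_t(x)|,|S_t(y)|\le n^{5/6}$ for $t\le n$.

We construct paths $\Gamma_i$ from $x$ to $y$ on which $|S_{im}|\le b_i$, where
\[
b_i=C_2n^{5/6}+(i-1)C_3\sqrt{n\log n}.
\]
Let $\Gamma_1=[x,y]$, which works by Lemma~\ref{lem:osc} for large $C_2\geq1$. Given $\Gamma_i$, follow it by a nearest-neighbour path in $e^{-im}\Z^2$. Go around each closed $*$-cluster along its outer boundary, which is open and connected \cite[Chapter 2]{Ke}. This yields an open path within distance $Cne^{-im}$ of $\Gamma_i$, with endpoints that close to $x$ and $y$.

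At each site $z$ of this path put $Y=S_{im}(z)$, so that $|Y|\le b_i+C\sqrt{n\log n}$. Choose the circuit belonging to $\mathbf e=Y/|Y|$, with $\mathbf e$ arbitrary if $Y=0$. On this circuit,
\[
|Y+Z_i|^2\le(|Y|+2m^{0.6})^2+C_1^2m^2,\qquad|S_{(i+1)m}-Y-Z_i|\le C\sqrt n.
\]
Since $m^2/b_i\le\sqrt n$, we get $|S_{(i+1)m}|\le b_{i+1}$ for large $C_3$. Circuits of neighbouring sites intersect. Join the first and last circuits to $x$ and $y$ by segments of length at most $Cne^{-im}$. On these segments $|S_{(i+1)m}|\le n^{5/6}+C\sqrt{nm}\le b_1$. The resulting set contains a path $\Gamma_{i+1}$.

Finally, $b_I\le n^{0.85}$ for large $n$, and all $\Gamma_i$ stay within distance $Cne^{-m}$ of $[x,y]$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Theorems~\ref{thm:A} and~\ref{thm:B} rest on the following statement. Primes refer to the field $S'$.

\begin{proposition}\label{prop:star}
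Let $S,S'$ be arbitrarily coupled $\star$-scale invariant fields with values in $\R^N,\R^{N'}$, and let $A,A'$ be sets of exponents. Assume that $d\ge3$, or that neither $A$ nor $A'$ contains two vectors of equal norm. Almost surely, whenever $\sum_Af_a\mu_a=\sum_{A'}f'_b\mu'_b$ on a ball $B$ with continuous positive weights, there is a bijection $\pi\colon A\to A'$ which preserves inner products and satisfies $f_a\mu_a=f'_{\pi(a)}\mu'_{\pi(a)}$ on $B$.
\end{proposition}

\subsection{Proofs of Theorems \ref{thm:A} and \ref{thm:B} assuming Proposition \ref{prop:star}}\label{sec:AB}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Cover $D$ by countably many balls $B$ on which $X=S+H$ and $X'=S'+H'$. By (M1), the functions $H$ and $H'$ can be absorbed in the weights, so Proposition~\ref{prop:star} gives a bijection $\pi_B$ for each ball. By (M1) and (M2), the measures $\nu_b^{X'}$ are mutually singular and charge every open set. Thus the bijections of two intersecting balls agree. As $D$ is connected, they all equal one bijection $\pi$.

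Along a deterministic subsequence, (M4) holds almost surely for a countable dense family of test functions. Multiplying $\mu_a$ by a continuous positive $f$ adds $\log f+o(1)$ to $\log(\mu_a*\rho_\eps)$, locally uniformly. Since $|\pi(a)|=|a|$, the counter terms agree, and the identity between the fields follows.

For the last assertion let $M=\sum_A\nu_a^X$, and let $X'$ be a conditionally independent copy of $X$ given $M$. If $A$ spans $\R^N$, then $\pi$ extends to some $O\in O(A)$, and $X'=OX$. Two conditionally independent copies of the orbit are thus equal, so the orbit is a function of $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We show that $:\!X^2\!:$ determines $\nu_1^X+\nu_{-1}^X$. Theorem~\ref{thm:A} with $A=\{1,-1\}$ and the symmetry $X\mapsto-X$ then give the result.

The function $Q_\eps=(:\!X^2\!:)*\rho_\eps+\E X_\eps^2$ is determined by the Wick square. Fix $x$ in a compact set. All bounds below are uniform in $x$ and in small $\eps$. With $Y(\zeta)=X(x+\eps\zeta)-X_\eps(x)$, we have
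\[
V:=Q_\eps(x)-X_\eps(x)^2=\int\rho(\zeta):\!Y(\zeta)^2\!:d\zeta.
\]
On the unit ball, $Y$ has covariance $\log|\zeta-\zeta'|^{-1}+O(1)$, and its covariance with $X_\eps(x)$ is bounded. Let $\P^\pm$ have density proportional to $e^{\pm X_\eps(x)}$. Under $\P^\pm$ the field $Y$ is shifted by a bounded function. Thus $V$ is a Gaussian polynomial of degree two with bounded second moment, and hypercontractivity gives $\P^\pm(|V|>t)\le Ce^{-ct}$. Also $|X_\eps(x)|\to\infty$ in $\P^\pm$-probability. Put
\[
V'=\Big|\sqrt{Q_\eps(x)^+}-|X_\eps(x)|\Big|\le\min\big\{|V|^{1/2},\,|V|/|X_\eps(x)|\big\}.
\]
By uniform integrability,
\[
\eps^{1/2}\,\E\Big|e^{\sqrt{Q_\eps(x)^+}}-e^{|X_\eps(x)|}\Big|\le C\sum_\pm\E^\pm\big[e^{V'}-1\big]\longrightarrow0.
\]
Since $0\le e^s+e^{-s}-e^{|s|}\le1$, the measures $\eps^{1/2}\exp\sqrt{Q_\eps^+}\,dx$ converge in probability to $\nu_1^X+\nu_{-1}^X$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:star}}

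The dimension enters only through the next result, which is proved in Section~\ref{sec:bend}.

\begin{proposition}\label{prop:path}
Let $d\ge3$. Fix $\gamma>0$, a unit vector $\mathbf e\in\R^N$, distinct $x,y\in\R^d$ and a neighbourhood $O$ of $[x,y]$. Put $\widehat S_t=S_t+\gamma\mathbf e\,(K_t(x,\cdot)+K_t(y,\cdot))$. With high probability there is a path from $(x,n)$ to $(y,n)$ in $O\times[n/2,n]$ along which
\[
\mathbf e\cdot\widehat S>n^{0.89}\qquad\text{and}\qquad|\widehat S-(\mathbf e\cdot\widehat S)\mathbf e|<n^{0.86}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:star}]
All null sets discarded below are independent of $B$ and of the weights. Let $M$ be the common value of the two sums.

\emph{Step 1: separating the norms.} By (M2) and \eqref{eq:max}, for $\mu_a$-almost every $x\in B$,
\[
L_n(M,x)/n\longrightarrow\max_{b\in A}\big(a\cdot b-|b|^2/2\big)=|a|^2/2.
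\]
The restriction of $M$ to the set where this limit equals $\gamma^2/2$ is therefore both $\sum_{|a|=\gamma}f_a\mu_a$ and $\sum_{|b|=\gamma}f'_b\mu'_b$. If the norms are distinct, this defines $\pi$. Otherwise $d\ge3$, and we construct $\pi$ for one norm at a time. So in Steps 2--4 all vectors in $A$ and $A'$ have the same norm $\gamma$.

\emph{Step 2: detecting ties.} Let $h_t(x)=\max_{a\in A}a\cdot S_t(x)$, and call a maximizer a \emph{leader} of $S$ at $(x,t)$. Let $\Delta_t(x)$ be the gap between the two largest values of $a\cdot S_t(x)$, with $\Delta_t=\infty$ if $|A|=1$. By \eqref{eq:max},
\begin{equation}\label{eq:hh}
h_n=h'_n+O\big(\sqrt{n\log n}\big)\quad\text{locally uniformly in }B.
\end{equation}
Let $E\subset B$ be compact. We claim that for all large integers $n$ and all $x\in E$,
\begin{equation}\label{eq:tie}
\Delta_n(x)\ge n^{0.85}\quad\Longrightarrow\quad\Delta'_n(x)\ge n^{0.55}.
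\end{equation}
Suppose that this fails at $x$. Let $a$ be the leader of $S$ at $(x,n)$. Let $v$ be the midpoint of the two exponents giving the largest values for $S'$. Then $\gamma-|v|\ge c$, because $A'$ is finite. By Lemma~\ref{lem:median}, some ball $B_{n,i}(x)$ is good for both fields. Let $y$ minimize $a\cdot(S_{n+m}-S_n)$ on its closure, where $m=\lceil n^{0.6}\rceil$.

Lemma~\ref{lem:osc} gives $|S_{n+m}(y)-S_n(x)|\le Cn^{0.8}$, so $a$ is still the leader at $(y,n+m)$. It also gives $|S_n(y)-S_n(x)|=o(m)$, and likewise for $S'$. Property (b) now yields
\begin{align*}
h_{n+m}(y)&=h_n(x)-\sqrt{2d}\,\gamma m+o(m),\\
h'_{n+m}(y)&\ge v\cdot S'_{n+m}(y)\ge h'_n(x)-\sqrt{2d}\,|v|m-o(m).
\end{align*}
This contradicts \eqref{eq:hh} for large $n$, and proves \eqref{eq:tie}.

\emph{Step 3: following a leader.} Put
\[
\mathcal U_a=\{(x,t):(a-b)\cdot S_t(x)>t^{0.88}\text{ for all }b\in A\setminus\{a\}\}.
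\]
Apply \eqref{eq:tie} with $n=\lfloor t\rfloor$, together with Lemma~\ref{lem:osc}. For every compact $E\subset B$ we find $T$ such that $S'$ has a unique leader at each point of $\mathcal U_a\cap(E\times[T,\infty))$. By continuity, this leader is constant along paths in that set.

Let $\ell(x)$ be the leader of $S$ at $(x,t)$ for all large $t$, whenever this is well defined, and define $\ell'$ in the same way from $S'$. Note that $(a-b)\cdot a=|a-b|^2/2$. So if $S_t(x)/t$ tends to $a$ or to $a/2$, then $(x,t)\in\mathcal U_a$ for large $t$. For such $x\in B$ we have $\ell(x)=a$, and $\ell'(x)$ is defined.

\emph{Step 4: matching the summands.} Apply Proposition~\ref{prop:path} with $a/2$ in place of $\gamma\mathbf e$. Its event occurs for infinitely many $n$ almost surely. By (M3), the following holds for $\mu_{a/2}\otimes\mu_{a/2}$-almost every pair of distinct points $x,y$. For every neighbourhood $O$ of $[x,y]$ and infinitely many $n$, the points $(x,n)$ and $(y,n)$ are joined in $\mathcal U_a\cap(O\times[n/2,n])$. If $x,y\in B$, Step 3 gives $\ell'(x)=\ell'(y)$. Hence $\ell'$ equals a constant $\pi(a)$ at $\mu_{a/2}$-almost every point of $B$.

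Now let $x\in B$ satisfy $S_t(x)/t\to a$. For large $n$ take a good ball $B_{n,i}(x)$, and in it a point $y$ as in (c) with $\ell'(y)=\pi(a)$. On the segment $[x,y]$ we have $S_n=na+o(n)$. For $b\ne a$ and $s\ge0$,
\[
(a-b)\cdot S_{n+s}(y)\ge\tfrac12|a-b|^2n-o(n)+|a-b|\big(\tfrac14|a-b|-\theta\big)s\ge c(n+s).
\]
Thus the segment from $(x,n)$ to $(y,n)$ and the ray $\{y\}\times[n,\infty)$ lie in $\mathcal U_a$. By Step 3, $\ell'(x)=\pi(a)$.

We have shown that $\ell'=\pi\circ\ell$ holds $M$-almost everywhere. By symmetry, $\ell=\pi'\circ\ell'$ for some map $\pi'\colon A'\to A$. All summands are non-zero, so $\pi$ is a bijection. By (M2),
\[
f_a\mu_a=M|_{\{\ell=a\}}=M|_{\{\ell'=\pi(a)\}}=f'_{\pi(a)}\mu'_{\pi(a)}.
\]

\emph{Step 5: inner products.} Return to the full sets $A,A'$. For $\mu_a$-almost every $x\in B$, formula \eqref{eq:max} shows that $L_n(f_b\mu_b,x)/n$ converges to $a\cdot b-|b|^2/2$. Applied to $S'$, it gives the limit $\pi(a)\cdot\pi(b)-|\pi(b)|^2/2$. Since $\pi$ preserves norms, it preserves inner products.
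\end{proof}

\subsection{Proof of Proposition \ref{prop:path}}\label{sec:bend}

By invariance we may assume that $x,y\in P$ and that $\mathbf e$ is the first coordinate vector. In this section $(\mathsf y,\eps)$ denotes the variable in $\mathbb H$. Let $R$ be the reflection in the third spatial coordinate. The words even and odd refer to $R$.

\subsubsection{A conformal bump}

Fix a smooth non-zero function $\alpha_0\ge0$ with compact support in $(1/4,1/2)$. For small $\delta$ put
\[
\alpha=\delta\alpha_0,\qquad\lambda(s)=\exp\int_s^\infty(1-\cos\alpha(s'))\frac{ds'}{s'},\qquad h(s)=\int_s^\infty\lambda(s')\sin\alpha(s')\,ds'.
\]
For $\delta>0$ we have $1\le\lambda\le1+C\delta^2$ and $0\le h\le C\delta$, with $h\ge c\delta$ on $[0,1/4]$. For $\mathsf y=(z,\sigma,\sigma')\in\R^2\times\R\times\R^{d-3}$, define
\[
\widetilde\Phi(\mathsf y)=\Big(\lambda z+\lambda\sigma\sin\alpha\,\frac z{|z|},\ h+\lambda\sigma\cos\alpha,\ \lambda\sigma'\Big),
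\]
where $\alpha,\lambda,h$ are evaluated at $|z|$. This map is smooth and equals the identity for $|z|\ge1/2$. Since $(s\lambda)'=\lambda\cos\alpha$ and $h'=-\lambda\sin\alpha$, its derivative at each point of $P$ is $\lambda$ times an isometry.

Let $0\le\chi(\mathsf y,\eps)\le1$ be smooth and radial in $\mathsf y$, equal to $1$ on $\{|\mathsf y|\le3/4,\ \eps\le1/2\}$, and supported in $\{|\mathsf y|<1,\ \eps<1\}$. Put
\[
\Theta^0(\mathsf y,\eps)=\big(\mathsf y+\chi\,(\widetilde\Phi(\mathsf y)-\mathsf y),\ \eps\,(1+\chi\,(\lambda-1))\big).
\]
The map $\Theta^0$ is $O(\delta)$-close to the identity in every $C^i$ norm. So it is a diffeomorphism of the closed half-space. At points of $P\times\{0\}$ its derivative is $\lambda$ times an isometry that fixes the $\eps$-direction. Replacing $\delta$ by $-\delta$ conjugates $\Theta^0$ by $R$.

Let $r>0$, and take finitely many \emph{centres} in $P$ at mutual distances greater than $10r$. Let $\Theta$ act near each centre as a copy of $\Theta^0$ scaled by $r$, and as the identity elsewhere. Write $\Phi$ for its restriction to the boundary $\R^d$, and $\lambda(z)$ for its conformal factor at $z\in P$. Define a unitary operator on $L^2(\mathbb H)$ by
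\[
Uf=(f\circ\Theta)\,\mathrm{Jac}^{1/2},
\]
where $\mathrm{Jac}$ is the Jacobian of $\Theta$ for the measure of $\mathbb H$. It fixes functions supported in $\{\eps\ge r\}$ and preserves $L^2(\{\eps<r\})$. For $x'\in\R^d$ put $w_{x'}=U\kappa_{\Phi(x')}-\kappa_{x'}$.

\begin{lemma}\label{lem:kernel}
The function $w_{x'}$ is supported in $\{|x'-\mathsf y|\le\eps\}$. For $x'\in\R^d$ and $z\in P$,
\begin{gather}
|w_{x'}|\le C\delta\min\Big\{\frac{\eps+\dist(x',P)}r,\frac r\eps\Big\},\qquad|\nabla_{x'}w_{x'}|\le\frac C\eps,\label{eq:w1}\\
|(1-r^2\Delta_z)w_z|\le C\delta\frac r\eps,\qquad|w_z+w_z\circ R|\le C\delta^2.\label{eq:w2}
\end{gather}
Here $\Delta_z$ is the Laplacian of $P$.
\end{lemma}

\begin{proof}
By scaling, $r=1$. The statement on the support holds because $\Theta-\mathrm{id}$ is $C\delta$-Lipschitz and $u$ is supported in $B(0,1/2)$. For $\eps\ge1$ we have $w_{x'}=\kappa_{\Phi(x')}-\kappa_{x'}$, and the first three bounds follow from $\|\Phi-\mathrm{id}\|_{C^2}\le C\delta$.

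For $\eps\le1$ only one centre matters. Write $w_{x'}(x'+\eps\zeta,\eps)=F(\delta,x',\zeta,\eps)$ with $|\zeta|\le1$. The difference $\Theta(x'+\eps\zeta,\eps)-\Theta(x',0)$ is $\eps$ times a smooth function. Also $\mathrm{Jac}=(\eps/\eps')^{d+1}\det D\Theta$, where $\eps'$ is the last coordinate of $\Theta$. Hence $F$ is smooth up to $\eps=0$.

The function $F$ vanishes for $\delta=0$. It also vanishes when $\eps=0$ and $x'\in P$, because $D\Theta$ is a similarity there and $u$ is radial. So $F=O(\delta(\eps+\dist(x',P)))$. For $x'\in P$, its derivatives in $\zeta$ and along $P$ are $O(\delta\eps)$. Differentiation in $x'$ at fixed $\mathsf y$ acts on $F$ as $\nabla_{x'}-\eps^{-1}\nabla_\zeta$. This gives the first three bounds.

Finally, $w_z\circ R$ is $w_z$ with $\delta$ replaced by $-\delta$. Since $w_z$ vanishes at $\delta=0$ and has a bounded second derivative in $\delta$, the last bound follows.
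\end{proof}

\subsubsection{A surface adapted to the field}

Set
\[
\delta=n^{-1/10},\qquad q=n^{-4},\qquad r_j=q^j,\qquad J=\Big\lfloor\frac n{8\log n}\Big\rfloor,
\]
so that $r_J\ge e^{-n/2}$. Let $\mathcal Z$ be the set of points of $e^{-n}\Z^2$ within distance $1$ of $[x,y]$. For $1\le j\le J$, let $\mathcal L_j$ be the set of points of $(r_j/10)\Z^2$ within distance $2$ of $[x,y]$ and at distance more than $4r_j$ from both $x$ and $y$. Two distinct points of $\mathcal L_j$ are adjacent if their distance is at most $10r_j$. The disjoint union $\mathcal L$ of these graphs has bounded degree.

Take a white noise $\widetilde W$ and independent fair bits $(\omega_p)_{p\in\mathcal L}$. Call $p$ \emph{isolated} if $\omega_p=1$ and $\omega$ vanishes at all neighbours of $p$. For isolated $p\in\mathcal L_j$, let $e_p$ be the $L^2(\mathbb H)$-normalization of
\[
\operatorname{sign}(\mathsf y_3)\1_{\{|\mathsf y-p|\le4r_j,\ r_j\le\eps\le2r_j\}},
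\]
and put $\xi_p=\widetilde W^1(e_p)$. The $e_p$ are odd and have disjoint supports. Let $B_p=1$ if $p$ is isolated and $\xi_p\ge1$, and $B_p=0$ otherwise. Then $(B_p)$ has a law of the type in Lemma~\ref{lem:spread}. Put $\mathcal G=\sigma(\omega,\xi)$.

Let $\Theta_j,\Phi_j,\lambda_j,U_j,w^j$ be the objects above for $r=r_j$ and the centres $\{p\in\mathcal L_j:B_p=1\}$. They take finitely many values. Define
\[
W_J=\widetilde W,\qquad W_{j-1}(f)=W_j(U_jf).
\]
Each $W_j$ agrees with $\widetilde W$ on $\{\eps\ge r_{j+1}\}$, and \emph{each $W_j$ is a white noise}. To see this, condition on $\omega$ and use downward induction. The operator $U_j$ is determined by $W_j$ on $\{\eps\ge r_j\}$, where it acts trivially. It acts unitarily on $L^2(\{\eps<r_j\})$, where $W_j$ is an independent white noise. We may therefore construct $S$ from $W_0$.

For $z\in P$ define
\[
z_J=z,\quad t_J=n,\qquad z_{j-1}=\Phi_j(z_j),\quad t_{j-1}=t_j-\log\lambda_j(z).
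\]
For large $n$ we have $|z_j-z|\le r_{j+1}$ and $0.9n\le t_j\le n$. Our surface is the continuous map $z\mapsto(z_0,t_0)$. It sends $x$ to $(x,n)$ and $y$ to $(y,n)$.

Let $\widehat w^j_z$ be $w^j_z$ restricted to the window $\sqrt q\,r_j\le\eps<r_j/\sqrt q$. These windows are disjoint. We claim that
\begin{equation}\label{eq:step}
U_jv_{z_{j-1},t_{j-1}}=v_{z_j,t_j}+\widehat w^j_z+\varrho^j_z,\qquad\|\varrho_z^j\|\le C\sqrt{nq}.
\end{equation}
The left side equals $(\kappa_{z_j}+w^j_{z_j})\1_{\{e^{-t_{j-1}}\le\eps'\le1\}}$, where $\eps'$ is the last coordinate of $\Theta_j$. If $|\mathsf y-z_j|\le\eps\le2e^{-t_j}$, then $\eps'/\eps=\lambda_j(z)+O(q)$. So on the support, this indicator differs from $\1_{\{e^{-t_j}\le\eps\le1\}}$ only for $\log\eps$ in an interval of length $O(q)$. By \eqref{eq:w1}, we have $|w^j_{z_j}|\le C\sqrt q$ outside the window, and $|w^j_{z_j}-w^j_z|\le C\sqrt q$ inside it. A cone $\{|x'-\mathsf y|\le\eps\}$ has constant measure per unit of $\log\eps$. This proves \eqref{eq:step}.

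Apply $W_j$ to \eqref{eq:step} and sum over $j$. With $G(z)=\widetilde W(v_{z,n})$ and $\widehat w_z=\sum_j\widehat w_z^j$, we obtain
\[
S_{t_0}(z_0)=G(z)+\widetilde W(\widehat w_z)+\sum_{j=1}^JW_j(\varrho_z^j)\qquad(z\in\mathcal Z).
\]
For given $z$, the functions $\widehat w_z$ and $\varrho^j_z$ depend only on the $B_p$ with $p\in\mathcal L_i$ and $|p-z|\le5r_i$ for some $i$. These are $O(J)$ bits. So, over all $z\in\mathcal Z$, there are at most $e^{3n}$ possible functions. By a union bound, with high probability $|W_j(f)|\le C\sqrt n\|f\|$ for all $j$ and all $f$ among these functions and their even parts.

The remainders thus contribute $O(1)$. By \eqref{eq:w2}, the even part of $\widehat w_z$ has norm at most $C\delta^2\sqrt n$, so it contributes $O(n^{0.8})$.

Let $o_z$ be the odd part of $\widehat w_z$. For isolated $p\in\mathcal L_j$,
\[
\langle o_z,e_p\rangle=\langle\kappa_{\Phi_j(z)}-\kappa_z,e_p\rangle.
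\]
This vanishes unless $B_p=1$ and $|z-p|\le r_j/2$. In that case it is a fixed positive multiple of
\[
\int_1^2\frac{ds}s\int_{\{|\zeta_3|\le h(|z-p|/r_j)/s\}}u(\zeta)\,d\zeta,
\]
which is non-negative, and at least $c\delta$ if $|z-p|\le r_j/4$.

Fix a smooth function $0\le\varphi\le1$ on $P$, supported in $B(0,1/4)$ and equal to $1$ on $B(0,1/10)$. Put $\varphi_p=\varphi((\cdot-p)/r_j)$ for $p\in\mathcal L_j$. Define
\[
V^1(z)=\widetilde W^1\Big(o_z-\sum_p\langle o_z,e_p\rangle e_p\Big),\qquad V^i(z)=\widetilde W^i(o_z)\quad(i\ge2).
\]
Recall that $\xi_p\ge1$ when $B_p=1$. We conclude that with high probability, for all $z\in\mathcal Z$,
\begin{equation}\label{eq:pullback}
\begin{aligned}
S^1_{t_0}(z_0)&\ge G^1(z)+V^1(z)+c_1\delta\sum_pB_p\varphi_p(z)-Cn^{0.8},\\
S^i_{t_0}(z_0)&=G^i(z)+V^i(z)+O(n^{0.8})\qquad(i\ge2).
\end{aligned}
\end{equation}
The functions $v_{z,n}$ are even, and the function defining $V^1(z)$ is orthogonal to all $e_p$. Hence, given $\mathcal G$, the $2N$ fields $G^i,V^i$ are independent and centred Gaussian, and $G$ has the law of $S_n$ on $P$.

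\subsubsection{Comparison with the flat field}

The noise $V$ has amplitude of order $\delta$ at each scale, just like the gain. We absorb it in $G$ at a cost of order $\delta^2$.

Let $\Sigma$ be the covariance matrix of $G^1$ on $\mathcal Z$ plus the identity matrix. We regard a vector $b\in\R^{\mathcal Z}$ as a signed measure on $P$, and write $\Sigma(b)$ for the quadratic form.

\begin{lemma}\label{lem:forms}
For all $b\in\R^{\mathcal Z}$ and all $i$,
\[
\Var\big(b(V^i)\mid\mathcal G\big)\le C\delta^2(\log n)\,\Sigma(b),\qquad\sum_{p\in\mathcal L}b(\varphi_p)^2\le C\,\Sigma(b).
\]
\end{lemma}

\begin{proof}
Let $b^j=(1-r_j^2\Delta)^{-1}b\in L^2(\R^2)$ and $\mathcal Q=\sum_{j=1}^Jr_j^2\|b^j\|_2^2$. For a test function $\psi$ we have $b(\psi)=\int b^j(1-r_j^2\Delta)\psi$. By \eqref{eq:w2} and the Cauchy--Schwarz inequality,
\[
\Big|\sum_zb_zw^j_z(\mathsf y,\eps)\Big|^2\le C\delta^2r_j^2\int_{\{z\in P:\,|z-\mathsf y|\le\eps\}}|b^j(z)|^2dz.
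\]
Integrate over the $j$th window, which has length $4\log n$ in $\log\eps$, and sum over $j$. This gives $\|\sum_zb_z\widehat w_z\|^2\le C\delta^2(\log n)\mathcal Q$. Projections do not increase the norm, so the same bound holds for the conditional variance. Similarly, $b(\varphi_p)^2\le Cr_j^2\int_{B(p,r_j)}|b^j|^2$ for $p\in\mathcal L_j$, and so $\sum_pb(\varphi_p)^2\le C\mathcal Q$.

It remains to show that $\mathcal Q\le C\Sigma(b)$. Plancherel's theorem and summation of geometric series give
\[
\mathcal Q\le C\int_{\R^2}|\hat b(\zeta)|^2\min\Big\{\frac1{1+|\zeta|^2},\frac{e^{2n}}{|\zeta|^4}\Big\}d\zeta.
\]
The field $G^1$ has spectral density proportional to $\int_0^ne^{-2s}\hat k(e^{-s}\zeta)\,ds$, where $\hat k$ is the Fourier transform of $k|_P$. We have $\hat k\ge0$ because $k$ is positive definite. We have $\hat k\ge c$ on the unit disc because $k\ge0$ is supported in the unit ball. So the density is at least $c/(1+|\zeta|^2)$ for $|\zeta|\le e^{n-1}$, and these frequencies contribute at most $C\Var b(G^1)$.

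The function $\hat b$ is $2\pi e^n\Z^2$-periodic with mean square $\sum_zb_z^2$. The remaining frequencies therefore contribute at most $C\sum_zb_z^2$.
\end{proof}

We now finish the proof, enlarging the probability space when needed. Add independent standard Gaussians to the coordinates of $G^i+V^i$ on $\mathcal Z$. With high probability they are all $O(\sqrt n)$. Apply Lemma~\ref{lem:cov} conditionally on $\mathcal G$, with $\alpha=C\delta^2\log n$. We get independent centred Gaussian vectors $Y^i$ with covariance $\Sigma$, independent of $\mathcal G$. The diagonal entries of $\Sigma$ equal $n+1$, and $|\mathcal Z|\le Ce^{2n}$. So with high probability
\begin{equation}\label{eq:absorb}
\max_{\mathcal Z}|G^i+V^i-Y^i|\le Cn^{0.8}\log n.
\end{equation}

By the second bound of Lemma~\ref{lem:forms}, for a small constant $c_2$ we can write $Y^1=Y^0+c_2\sum_p\eta_p\varphi_p$. Here $Y^0$ is Gaussian, the $\eta_p$ are standard Gaussians, and $Y^0$, the $\eta_p$, $Y^2,\dots,Y^N$ and $\mathcal G$ are all independent. Apply Lemma~\ref{lem:spread} with $c_1\delta/c_2$ in place of $\delta$ and $\Lambda=\log n$. Since $\varphi_p\ge0$,
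\begin{equation}\label{eq:gain}
Y^1+c_1\delta\sum_pB_p\varphi_p\ge\overline Y^1+c_0c_1\delta\,\Xi,
\end{equation}
where
\[
\overline Y^1=Y^0+c_2\sum_p\eta'_p\varphi_p,\qquad\Xi=\sum_p\1_{\{|\eta_p|\le\log n\}}\varphi_p.
\]
The vector $(\overline Y^1,Y^2,\dots,Y^N)$ has the same law as $(Y^1,\dots,Y^N)$. It can thus be coupled with a copy $\overline S$ of $S$ so that, with high probability, it differs from $\overline S_n$ by $O(\sqrt n)$ on $\mathcal Z$.

Let $j_0=\lceil J/2\rceil$. Suppose first that $z\in\mathcal Z$ is at distance more than $5r_{j_0}$ from $x$ and $y$. For each $j_0\le j\le J$ there is $p\in\mathcal L_j$ with $\varphi_p(z)=1$. Hence
\[
\P(\Xi(z)<J/4)\le2^J\big(2e^{-(\log n)^2/2}\big)^{J/4}\le e^{-cn\log n}.
\]
So with high probability $\delta\,\Xi(z)\ge cn^{0.9}/\log n$ for all such $z$.

Suppose instead that $|z-x|\le5r_{j_0}$. Then $z_{j_0-1}$ is within $6r_{j_0}$ of $x$ and is fixed by every $\Phi_j$ with $j<j_0$. By \eqref{eq:K}, $K_{t_0}(x,z_0)\ge n/5$. The same holds near $y$.

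Both $\Xi$ and $K$ are non-negative everywhere. Combining the two cases with \eqref{eq:pullback}--\eqref{eq:gain}, we find that with high probability, for all $z\in\mathcal Z$,
\begin{equation}\label{eq:final}
\widehat S^1_{t_0}(z_0)\ge\overline S^1_n(z)+\frac{cn^{0.9}}{\log n},\qquad|\widehat S^i_{t_0}(z_0)-\overline S^i_n(z)|\le Cn^{0.8}\log n\quad(i\ge2).
\end{equation}

Next we pass from $\mathcal Z$ to the plane. Since $|z_j-z|\le qr_j$, we have $\|D\Phi_j(z_j)\|\le(1+Cq)\lambda_j(z)$. So the derivative of $z\mapsto z_0$ has norm at most $2e^{n-t_0}$. Also $|\nabla_zt_0|\le C/r_J\le Ce^{n/2}$. Moving $z$ by $e^{-n}$ therefore changes $t_0$ by at most $1$ and $z_0$ by at most $Ce^{-t_0}$. This changes $K_{t_0}(\cdot,z_0)$ by $O(1)$ and, by Lemma~\ref{lem:osc}, both fields by $O(\sqrt n)$. After adjusting the constants, \eqref{eq:final} holds for all $z\in P$ within distance $1/2$ of $[x,y]$.

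By Lemma~\ref{lem:flat}, with high probability there is a path from $x$ to $y$ in $P$, inside any fixed neighbourhood of $[x,y]$, on which $|\overline S_n|\le n^{0.85}$. Since $|z_0-z|\le r_1\to0$, its image under $z\mapsto(z_0,t_0)$ has all the properties in Proposition~\ref{prop:path}.\qed

\subsection{Proof of Theorem \ref{thm:C}}

Let $\mathbb D$ be the unit disc, and let $D$ be $\mathbb D$ or $(-1,1)$. After a rotation of $\R^N$, the reflection changes the sign of the first coordinate. Let $\Gamma$ be the first component of the planar field.

We use the Miller--Sheffield coupling \cite[Section 4]{ASW}, in the normalization \eqref{eq:cov}. It provides disjoint simply connected domains $O_j\Subset\mathbb D$, which cover any fixed point almost surely, and a decomposition
\[
\Gamma=\sum_j(\pi s_j\1_{O_j}+\Gamma_j).
\]
Given the domains, the $s_j$ are fair signs and the $\Gamma_j$ are zero-boundary GFFs in $O_j$, all independent. Let $O(x)$ be the domain containing $x$, and let $\CR$ denote the conformal radius. Then $T(x)=\log\CR(x,\mathbb D)-\log\CR(x,O(x))$ has the law of the exit time of Brownian motion from $[-\pi,\pi]$, see \cite{SSW,ASW}.

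Multiply the terms of the decomposition by new independent fair signs, and keep the other components. This gives a field $X'$ with the law of $X$. On each $O_j$ it equals $X$ or its reflection. Hence $M=\sum_A\nu_a^X$ and $M'=\sum_A\nu_a^{X'}$ agree on $\bigcup_jO_j$.

Neither measure charges the complement, by a first moment computation of the kind used in \cite{APS}. Condition on the domains and on the $s_j$. On $\bigcup_jO_j$, the conditional mean of $\nu_a^X$ has density $\exp(\pi a_1s_j-a_1^2T(x)/2)$, $x\in O_j$, with respect to $\E\nu_a^X$. This density has expectation $\cosh(\pi a_1)\E e^{-a_1^2T(x)/2}=1$. Thus $M=M'$.

Infinitely many $O_j$ meet $D$, and $X^1$ vanishes identically on none of these intersections. So the law of $X'$ given $X$ has no atoms. For any measurable map $F$ it follows that
\[
\P(X=F(M))=\P(X'=F(M'))=\P(X'=F(M))=0.
\]
This excludes atoms in the conditional law of $X$ given $M$.

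For $N=1$, let $\bar\nu_{\pm\gamma}$ be the chaos measures normalized to have mean $dx$. Then $\gamma^{-2}(\bar\nu_\gamma+\bar\nu_{-\gamma}-2\,dx)\to\;:\!X^2\!:$ in $L^2$ against test functions as $\gamma\to0$, by the Wiener chaos expansion. So $X$ and $X'$ have the same Wick square, and the same argument applies.\qed

\section{Applications}\label{sec:app}

\subsection{Sums of independent chaos measures}

\begin{corollary}
Let $X^1,\dots,X^N$ be independent log-correlated Gaussian fields on $D$, let $0<\gamma_i\le\sqrt{2d}$, and put $M=\sum_i\nu_{\gamma_i}^{X^i}$.
\begin{enumerate}
\item If $d\ge3$, then $M$ determines the unordered family of pairs $(\gamma_i,X^i)$.
\item For the fields of Theorem~\ref{thm:C} and sub-critical $\gamma_i$, it does so if and only if the $\gamma_i$ are distinct.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $A$ consist of the coordinate vectors of $\R^N$ multiplied by the $\gamma_i$. Then $O(A)$ consists of the permutations of coordinates that preserve the $\gamma_i$, and Theorem~\ref{thm:A} gives the first claim. For distinct $\gamma_i$, Proposition~\ref{prop:star} holds in every dimension, and so does the proof of Theorem~\ref{thm:A} in Section~\ref{sec:AB}. If two $\gamma_i$ coincide, exchanging the two coordinates is a reflection that preserves $A$. Theorem~\ref{thm:C} then shows that $M$ does not determine $X$ up to finitely many choices.
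\end{proof}

\subsection{Examples}

Let $d\ge3$. For $A=\{\gamma,-\gamma\}$, the measure $\sum_A\nu_a^X$ is the sinh-Gordon potential, and it determines the field up to sign. If $A$ is a system of simple roots, scaled to be a set of exponents, it is the Toda potential, whose planar version is studied in \cite{CRV}. Then $O(A)$ is the automorphism group of the Dynkin diagram, for an irreducible root system. For types $B_n$, $C_n$, $E_7$, $E_8$, $F_4$ and $G_2$ this group is trivial, so one scalar measure determines the whole vector-valued field.

Each of these conclusions is an almost sure identity between measurable functions of $X$. It therefore remains true under any law that is absolutely continuous with respect to the Gaussian one. The same applies to the recovery of $\{X,-X\}$ from the Wick square in Theorem~\ref{thm:B}.

\end{document}
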